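\documentclass[11pt]{article}

\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newenvironment{proof}[1][Proof]{\noindent{\it #1.}}{\nopagebreak\hfill\rule{2mm}{2mm}\medskip}

\def\C{{\mathbb C}}
\def\E{{\mathbb E}}
\def\F{{\mathbb F}}
\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\P{{\cal P}}
\def\Q{{\cal Q}}
\def\Ad{{\rm Ad}\,}
\def\Aut{{\rm Aut}}
\def\id{{\rm id}}
\def\eps{\varepsilon}

\begin{document}

\title{\bf The Neshveyev--St{\o}rmer conjecture: a counterexample, and rigidity of mixing actions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $T$ be a free ergodic measure-preserving action of a countable abelian group, and let $S_T$ be the masa generated by the group in the crossed product $R_T$. Neshveyev and St{\o}rmer conjectured that for weakly mixing actions the pair $(R_T,S_T)$ determines the group and the action. They proved this assuming in addition that the Cartan subalgebras are inner conjugate. We show that the conjecture is false: the pair need not determine the group, nor the action when the group is given. On the other hand, we remove the additional assumption for all mixing actions of non-torsion groups, for weakly mixing positive entropy actions of finitely generated groups, and for a generic transformation. In the first two cases we describe all isomorphisms of the pairs. We also prove that the entropy of an arbitrary ergodic transformation is a conjugacy invariant of $S_T$.
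\end{abstract}

\section{Introduction}

A free ergodic measure-preserving action $T$ of a countably infinite abelian group $G$ on a Lebesgue space $(X,\mu)$ produces a copy $R_T=L^\infty(X)\rtimes G$ of the hyperfinite II$_1$-factor. It contains two maximal abelian subalgebras (masas), the Cartan subalgebra $C_T=L^\infty(X)$ and the group algebra $S_T$. We call $S_T$ and $S_{T'}$ conjugate if an isomorphism $\gamma\colon R_T\to R_{T'}$ maps one onto the other. We call $T$ and $T'$ conjugate if they are isomorphic up to an isomorphism of the acting groups.

Neshveyev and St{\o}rmer \cite[Theorems 4.1 and 4.2]{NS} proved that weakly mixing actions with conjugate masas are conjugate, provided that $\gamma(C_T)$ is inner conjugate to $C_{T'}$, and they described all such $\gamma$. Their main conjecture is that the proviso is unnecessary. They also stated a strong conjecture, that the proviso holds for every automorphism of $(R_T,S_T)$, and a weak one, that the masa determines the entropy.

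Popa \cite[Theorem 0.7]{Po} confirmed the main conjecture for clustering actions, a class containing the Bernoulli shifts. Related arguments for mixing Gaussian actions are due to Boutonnet \cite{Bo}. Chifan and Das \cite{CD} studied the analogous question for icc groups. They solved it for mixing extensions of free distal actions and left the mixing case open. We know of no earlier counterexample, and of no earlier result covering all mixing transformations.

In Section~\ref{s2} we fix notation and show, by a joining argument, that the actions are conjugate as soon as $\gamma$ maps group elements to scalar multiples of group elements.

In Section~\ref{s3} we disprove the main conjecture. We construct weakly mixing actions of a group of exponent $2$ and of a group of exponent $4$ whose masas are conjugate. From these we obtain two non-conjugate weakly mixing actions of one group with conjugate masas.

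In Section~\ref{s4} we prove the main and the strong conjectures for every action which is not partially rigid and is weakly mixing on some finitely generated subgroup. Nothing is assumed about the second action. This covers all mixing actions of non-torsion groups, and all weakly mixing positive entropy actions of finitely generated groups. The strong conjecture, in contrast, fails for every rigid weakly mixing action.

Section~\ref{s5} gives a spectral condition which implies the main conjecture and holds for a generic transformation. In Section~\ref{s6} we prove the entropy conjecture for all ergodic transformations.

The groups in our counterexamples are torsion groups. We do not decide the main conjecture for partially rigid transformations outside the class of Section~\ref{s5}, nor for general mixing actions of torsion groups.

\section{Crossed products with a common masa}\label{s2}

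Throughout, groups are countably infinite and abelian, and actions are free, ergodic and measure-preserving. Let $T$ be an action of $G$ on $(X,\mu)$ and $T'$ an action of $H$ on $(X',\mu')$. If their masas are conjugate, we identify the two crossed products by means of $\gamma$ and write
\begin{equation}\label{double}
M=B\rtimes_\alpha G=C\rtimes_\beta H,\qquad A=S_T=S_{T'},
\end{equation}
where $B=L^\infty(X)$ and $C=L^\infty(X')$. The canonical unitaries are $u_g$ and $v_h$, and each of these two families is an orthonormal basis of $L^2(A)$. We write $\tau$ for the trace and put $\hat a(g)=\tau(au_g^*)$ for $a\in L^2(A)$. The conditional expectation $E_A$ is the orthogonal projection onto the vectors in $L^2(M)$ fixed by all $\Ad u_g$.

We use two known facts. First, $A$ is singular if and only if $T$ is weakly mixing (\cite{Ni}, \cite[Theorem 2.1]{NS}). In particular, $T$ is weakly mixing if and only if $T'$ is. Second, a unitary in $A$ which normalizes $B$ is a scalar multiple of some $u_g$. Consequently, an isomorphism respecting both $S_T$ and $C_T$ is induced by a conjugacy of the actions, up to a dual automorphism \cite[Proposition 2.2 and its proof]{NS}.

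The action $T$ is {\it rigid} if $\alpha_{g_n}\to\id$ for some sequence $g_n\to\infty$. It is {\it partially rigid} if there are $c>0$ and $g_n\to\infty$ such that $\liminf_n\mu(E\cap T_{g_n}E)\ge c\mu(E)$ for all measurable $E$. Rigid actions are partially rigid.

\begin{proposition}\label{join}
In the situation {\rm(\ref{double})}, suppose that every $v_h$ is a scalar multiple of some $u_g$. Then $T$ and $T'$ are conjugate. If moreover $T$ is not rigid, then $C=w^*Bw$ for a unitary $w\in A$.
\end{proposition}

\begin{proof}
The correspondence $h\mapsto g$ is a group isomorphism, and we use it to identify $H$ with $G$. Then $\Ad u_g$ restricts to $\alpha_g$ on $B$ and to $\beta_g$ on $C$.

The left action of $B$ and the right action of $C$ on $L^2(M)$ commute. The spectral measure of the vector $1$ is a joining $\nu$ on $X\times X'$, with $\int b\otimes c\,d\nu=\tau(bc)$. The map $b\otimes c\mapsto bc$ extends to a unitary $V$ from $L^2(\nu)$ onto the closed span $\cal L$ of $BC$. It carries the diagonal action of $G$ to $g\mapsto\Ad u_g$.

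Let $(Z,\zeta)$ be the space of ergodic components of $\nu$. Then ${\cal K}=VL^2(Z)$ equals ${\cal L}\cap L^2(A)$, and $E_A{\cal L}\subset{\cal K}$ by the mean ergodic theorem. Suppose $\xi\in\cal L$ is orthogonal to $B\cal K$. For $b\in B$ the vector $b^*\xi$ lies in $\cal L$ and is orthogonal to $\cal K$, so $E_A(b^*\xi)=0$. Thus $\xi\perp BA$, whence $\xi=0$. So $B\cal K$ is total in $\cal L$, and likewise ${\cal K}C$ is total.

It follows that $X$ and $Z$ together generate the $\sigma$-algebra of $\nu$, and so do $X'$ and $Z$. By ergodicity, $Z$ is independent of $X$ and is independent of $X'$. We obtain an equivariant isomorphism $X\times Z\to X'\times Z$ of the form $(x,z)\mapsto(S_zx,z)$. Almost every $S_z$ is a conjugacy, which proves the first assertion.

Put $\phi_z(b)=b\circ S_z^{-1}$. For $f\in L^2(Z)$, $\xi=Vf$, $b\in B$ and $c\in C$ we have
\begin{equation}\label{fibre}
\|b\xi-\xi c\|_2^2=\int_Z|f(z)|^2\,\|\phi_z(b)-c\|_2^2\,d\zeta(z).
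\end{equation}
If $z$ is an atom of $\zeta$, then $\xi=V1_{\{z\}}$ satisfies $b\xi=\xi\phi_z(b)$ for all $b$. Then $\xi\xi^*\in L^1(A)$ commutes with $B$ and is therefore a scalar. So $\xi$ is a multiple of a unitary $w\in A$, and $w^*Bw=C$.

It remains to find an atom when $T$ is not rigid. In this case there are a finite set $F$ of unitaries in $B$ and $\kappa>0$ such that $\sum_{b\in F}\|\alpha_g(b)-b\|_2^2\ge\kappa$ for all $g\ne0$. Expanding in Fourier series gives
\begin{equation}\label{gap}
\sum_{b\in F}\|[a,b]\|_2^2\ge\kappa\|a-\tau(a)\|_2^2,\qquad a\in L^2(A).
\end{equation}
Given $\eps>0$, separability provides a set $Z_0$ of positive measure and unitaries $c_b\in C$ such that $\|\phi_z(b)-c_b\|_2\le\eps$ for $z\in Z_0$ and $b\in F$. By (\ref{fibre}), every unit vector $\xi\in VL^2(Z_0)$ satisfies $\|b|\xi|^2b^*-|\xi|^2\|_1\le2\eps$. The Powers--St{\o}rmer inequality gives $\|[|\xi|,b]\|_2^2\le2\eps$. By (\ref{gap}), $\||\xi|^2-1\|_1\le\eps'$, where $\eps'$ does not depend on $\xi$ and tends to $0$ with $\eps$.

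If $\zeta$ has no atoms, we can pick orthonormal $\xi_1,\xi_2\in VL^2(Z_0)$. The identity $4\xi_1\bar\xi_2=\sum_{k=0}^3i^k|\xi_1+i^k\xi_2|^2$ shows that $\|\xi_1\xi_2\|_1\le2\eps'$. For small $\eps$ this is absurd, since $|\xi_1|$ and $|\xi_2|$ are both close to $1$ in $L^2$.
\end{proof}

\section{A counterexample}\label{s3}

\begin{theorem}\label{counter}
There exist a weakly mixing action $T$ of $G=\bigoplus_{\mathbb N}\Z/2\Z$ and a weakly mixing action $T'$ of a group $H$, with $4H=0$ and $2H$ infinite, such that $S_T$ and $S_{T'}$ are conjugate.
\end{theorem}

We shall put a second group law on $\hat G$ by adding a bilinear carry term. A binary carry also occurs in OpenAI's counterexample to Connes' rigidity conjecture, see \cite{Zh} for an account. Here the difficulty is to find a second Cartan subalgebra adapted to the new law while making the action weakly mixing. This is achieved by an inverse limit along Schur complements.

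Let $V_0=\F_2$ and $V_{n+1}=V_n\oplus V_n\oplus V_n$. Define linear spaces $\Sigma_n$ of symmetric matrices acting on $V_n$, and symmetric matrices $J_n$, by $\Sigma_0=\F_2$, $J_0=0$ and
$$
\Sigma_{n+1}=\left\{\begin{pmatrix}Q&eI&0\\ eI&0&0\\ 0&0&R\end{pmatrix}:\ Q,R\in\Sigma_n,\ e\in\F_2\right\},\qquad
J_{n+1}=\begin{pmatrix}J_n&0&0\\ 0&0&I\\ 0&I&0\end{pmatrix}.
$$
Put
$$
G_n=V_n\oplus\Sigma_n,\qquad X_n=V_n\times(J_n+\Sigma_n).
$$
The group $G_n$ acts simply transitively on $X_n$ by addition. We regard characters of $G_n$ as functions on $X_n$, using the base point $(0,J_n)$. We embed $G_n$ in $G_{n+1}$ as the first block and put $G=\bigcup_nG_n$.

A point of $X_{n+1}$ consists of a vector $(x,x_1,x_2)$ and a matrix
$$
Q'=\begin{pmatrix}Q&eI&0\\ eI&0&I\\ 0&I&R\end{pmatrix},\qquad Q\in J_n+\Sigma_n,\quad R\in\Sigma_n,\quad e\in\F_2.
$$
Define $\pi_n\colon X_{n+1}\to X_n$ by sending this point to
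\begin{equation}\label{schur}
(x,Q)+e\,(x_2+Rx_1,\ R).
\end{equation}
The map $\pi_n$ is $G_n$-equivariant, and hence preserves the uniform measures. So $G$ acts freely, preserving the measure, on $X=\varprojlim(X_n,\pi_n)$. This is the action $T$.

\begin{lemma}
The action $T$ is weakly mixing.
\end{lemma}

\begin{proof}
For a function $f$ on $X_n$, let $\|f\|_*=\max_{\psi\in\hat G_n}|\E(f\psi)|$, where $\E$ is the uniform average. We claim that $\|f\circ\pi_n\|_*\le\frac12\|f\|_*$ if $\E f=0$.

A character of $G_{n+1}$ has the form $\psi'=\psi(x,Q)\psi_1(x_1,x_2,R)s^e$ with $s=\pm1$. Averaging first over $(x,Q)$ and then over $e$, we get
$$
\E\big((f\circ\pi_n)\psi'\big)=\tfrac12\,\E(f\psi)\Big(\E\psi_1+s\,\E\big(\psi(x_2+Rx_1,R)\,\psi_1\big)\Big).
$$
This vanishes if $\psi=1$, so let $\psi\ne1$. If $\psi_1\ne1$, the first term in the bracket vanishes. If $\psi_1=1$, the second one does, because $(x_2+Rx_1,R)$ is uniformly distributed on $G_n$. The claim follows.

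Let $\varphi$ be an eigenfunction of $T$ with $\|\varphi\|_2=1$. Its conditional expectation on $X_N$ is a multiple of a character of $G_N$. So for $f$ as above and all $N>n$ we have $|\int f\varphi\,d\mu|\le2^{n-N}\|f\|_*$. Thus $\varphi$ is orthogonal to all such $f$, and is constant.
\end{proof}

For $t\in V_n$ put $L_t(x,Q)=(x+Qt,Q)$. This formula defines an action of $V_n$ on $X_n$ and an action on $G_n$, and $L_t(\xi+g)=L_t\xi+L_tg$ for $\xi\in X_n$, $g\in G_n$.

\begin{lemma}\label{equiv}
For $t'=(t,t_1,t_2)\in V_{n+1}$ we have $\pi_nL_{t'}=L_t\pi_n$, and $L_{t'}$ restricts to $L_t$ on $G_n$.
\end{lemma}

\begin{proof}
The second assertion is clear. For the first, note that $Q't'=(Qt+et_1,\ et+t_2,\ t_1+Rt_2)$. So applying $L_{t'}$ changes the first component of (\ref{schur}) by
$$
Qt+et_1+e\big(t_1+Rt_2+R(et+t_2)\big)=(Q+eR)t,
$$
and does not change the second component $Q+eR$.
\end{proof}

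For $\psi\in\hat G_n$ define $t_\psi\in V_n$ by $\psi(x,0)=(-1)^{t_\psi\cdot x}$, and put
$$
(\psi*\psi')(x,Q)=\psi(x,Q)\,\psi'(x,Q)\,(-1)^{t_\psi\cdot Qt_{\psi'}},\qquad (x,Q)\in G_n.
$$
We have $t_{\psi*\psi'}=t_\psi+t_{\psi'}$, and the exponent is a symmetric bilinear form in $t_\psi,t_{\psi'}$. Hence $K_n=(\hat G_n,*)$ is an abelian group of exponent dividing $4$. The restriction maps $K_{n+1}\to K_n$ are surjective homomorphisms, so we can put $H_n=\hat K_n$ and $H=\bigcup_nH_n$.

We have $(\psi*\psi)(x,Q)=(-1)^{\sum_iQ_{ii}(t_\psi)_i}$, and the diagonals of the matrices in $\Sigma_n$ form a space of dimension $2^n$. Since $H_n\cong K_n$, it follows that $|2H_n|=2^{2^n}$. Thus $4H=0$ and $2H$ is infinite.

\medskip

\begin{proof}[Proof of Theorem \ref{counter}]
Let $M=R_T$ and $A=S_T=L^\infty(\hat G)$. An element $h\in H_n$ is a function on the set $\hat G_n$, and so defines a unitary $v_h\in A$. The map $h\mapsto v_h$ is a representation of $H$ which generates $A$.

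The factor $M$ is generated by the increasing subalgebras $M_n=L^\infty(X_n)\rtimes G_n=B(\ell^2(X_n))$. For $\psi\in K_n$ and $t=t_\psi$, define a unitary $W_\psi\in M_n$ by $W_\psi\eta=(\psi\eta)\circ L_t$ for $\eta\in\ell^2(X_n)$. Then
\begin{equation}\label{W}
W_\psi fW_\psi^*=f\circ L_t,\qquad W_\psi u_gW_\psi^*=\psi(g)u_{L_tg}
\end{equation}
for $f\in L^\infty(X_n)$ and $g\in G_n$. Moreover,
$$
W_\psi W_{\psi'}=(-1)^{t_\psi\cdot J_nt_{\psi'}}\,W_{\psi*\psi'}.
$$
As $J_n$ is symmetric, the $W_\psi$ commute, and they span an abelian $*$-algebra $C_n$.

Regarded as a function of $\varphi\in\hat G_n$, the element $\psi(g)u_{L_tg}$ takes the value $\psi(g)\varphi(L_tg)=(\varphi*\psi)(g)$. So $\Ad W_\psi$ acts on functions on $K_n$ by translation, that is,
$$
W_\psi v_hW_\psi^*=h(\psi)v_h,\qquad h\in H_n,\ \psi\in K_n.
$$
These relations imply that the $|G_n|^2$ unitaries $W_\psi v_h$ form an orthonormal basis of $M_n$. They also show that $C_n$ is maximal abelian in $M_n$ and is normalized by the $v_h$, and that $\tau(C_nv_h)=0$ for $0\ne h\in H_n$.

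Let $\psi'\in K_{n+1}$ have restriction $\psi\in K_n$. By (\ref{W}) and Lemma~\ref{equiv}, $\Ad W_{\psi'}$ agrees with $\Ad W_\psi$ on $M_n$. Hence $C_n$ commutes with $C_{n+1}$, and therefore $C_n\subset C_{n+1}$.

The abelian algebra $C=(\bigcup_nC_n)''$ is normalized by all $v_h$, satisfies $\tau(Cv_h)=0$ for $h\ne0$, and generates $M$ together with $A$. Thus $M=C\rtimes H$, and the group algebra of this decomposition is $A$. If $x\in M$ commutes with $C$, then $E_{M_n}(x)\in C_n'\cap M_n=C_n$ for all $n$, so $x\in C$. Hence the action $T'$ of $H$ on $C$ is free. It is ergodic because $M$ is a factor, and weakly mixing because $A$ is singular.
\end{proof}

Knowing the group does not repair the conjecture.

\begin{corollary}
The group $\Lambda=\bigoplus_{\mathbb N}(\Z/2\Z\oplus\Z/4\Z)$ has two non-conjugate weakly mixing actions whose masas are conjugate.
\end{corollary}

\begin{proof}
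Let $T''$ be a Bernoulli shift of $\Lambda$. An abelian group of bounded exponent is a direct sum of cyclic groups, so $G\times\Lambda\cong H\times\Lambda\cong\Lambda$. The product actions $T\times T''$ and $T'\times T''$ are weakly mixing, and their masas $S_T\otimes S_{T''}$ and $S_{T'}\otimes S_{T''}$ are conjugate.

Consider the following property of an action: there is a subgroup $\Lambda_0$, with $2\Lambda_0$ infinite, such that some element of the form $2\lambda$ acts non-trivially on the $\Lambda_0$-invariant functions. The action $T'\times T''$ has this property, with $\Lambda_0=H\times0$. The action $T\times T''$ does not. Indeed, $2\Lambda_0\subset0\times\Lambda$ and $T''$ is mixing, so the $\Lambda_0$-invariant functions lie in $L^\infty(X)$, on which $2(G\times\Lambda)$ acts trivially.
\end{proof}

\section{Isomorphisms of the pairs}\label{s4}

\begin{theorem}\label{rigidity}
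Let $T$ be an action of $G$ which is not partially rigid and whose restriction to some finitely generated subgroup is weakly mixing. Let $T'$ be any action of a group $H$, and $\gamma\colon R_T\to R_{T'}$ an isomorphism with $\gamma(S_T)=S_{T'}$. Then there exist isomorphisms $\iota\colon G\to H$ and $S\colon(X,\mu)\to(X',\mu')$ with $ST_g=T'_{\iota(g)}S$, a character $\chi\in\hat G$ and a unitary $w\in S_{T'}$ such that
$$
\gamma(fu_g)=\chi(g)\,w\,(f\circ S^{-1})\,v_{\iota(g)}\,w^*\qquad(f\in L^\infty(X),\ g\in G).
$$
\end{theorem}

\begin{corollary}\label{cases}
The conclusion of Theorem~\ref{rigidity} holds if

{\rm(i)} $T$ is mixing and $G$ is not a torsion group, or

{\rm(ii)} $T$ is weakly mixing of positive entropy and $G$ is finitely generated.
\end{corollary}

\begin{proof}
A mixing action is not partially rigid, and its restriction to an infinite cyclic subgroup is mixing. This gives (i). An action of positive entropy has a non-trivial Bernoulli factor \cite{OW}, and partial rigidity passes to factors. This gives (ii).
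\end{proof}

We prove the theorem in several steps, in the notation (\ref{double}). As in Popa's work \cite{Po}, the information we use is that the conjugates of a Cartan subalgebra by group elements commute with it. We apply this to perturbations of the $u_g$ by the dual action of $\hat H$. A local estimate then shows that a perturbation which is small on generators stays small on the whole subgroup they generate.

For a finite partition $\P$ of $X$ put $r_\P(g)=\sum_{P\in\P}\mu(P\cap T_gP)$. Call $\P$ {\it separating} if $r_\P(g)\le1/100$ for all $g\ne0$. Since $G$ is abelian, translates of a separating partition are separating.

\begin{lemma}\label{partition}
If $T$ is not partially rigid, then a separating partition exists.
\end{lemma}

\begin{proof}
Take an increasing sequence of finite partitions $\P_n$ which separates points. If the lemma fails, there are $g_n\ne0$ with $r_{\P_n}(g_n)>1/100$. By freeness, $r_{\P_n}(g)$ decreases to $0$ for each fixed $g\ne0$, so $g_n\to\infty$.

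Passing to a subsequence, we may assume that $\mu(E\cap T_{g_n}F)\to\nu(E\times F)$ for all $E,F$, where $\nu$ is a self-joining of $T$. Then $\nu(\bigcup_{P\in\P_m}P\times P)\ge1/100$ for every $m$, so the diagonal has measure at least $1/100$. The restriction of $\nu$ to the diagonal is invariant and dominated by $\mu$. By ergodicity it equals $c\mu$, with $c\ge1/100$. Hence $T$ is partially rigid.
\end{proof}

For a unitary $w\in A$ let
$$
d(w)=\|w-\tau(w)\|_2=(1-|\tau(w)|^2)^{1/2}.
$$
This is the distance from $w$ to the scalars, and $d(ww')\le d(w)+d(w')$. A {\it sign function} of a partition is a $\pm1$-valued function which is constant on its atoms.

\begin{lemma}\label{local}
Let $\P$ and $\Q$ be separating partitions, and let $w\in A$ be a unitary with $d(w)\le1/4$. Then there are sign functions $x$ of $\P$ and $y$ of $\Q$ such that $\|[wxw^*,y]\|_2\ge d(w)$.
\end{lemma}

\begin{proof}
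Choose all the signs independently and uniformly at random, and denote expectation by $\E$. Write $w=\lambda+a$ with $\lambda=\tau(w)$, and put $d=d(w)=\|a\|_2$. Since $x$ and $y$ commute,
$$
[wxw^*,y]=[\bar\lambda ax+\lambda xa^*,y]+[axa^*,y].
$$
The first commutator on the right equals
$$
\sum_{g\ne0}\Big(\bar\lambda\,\hat a(g)\,\alpha_g(x)+\lambda\,\overline{\hat a(-g)}\,x\Big)\big(\alpha_g(y)-y\big)u_g.
$$
For each $g\ne0$, the points $\omega$ and $T_{-g}\omega$ lie in different atoms of both partitions for all $\omega$ in a set of measure at least $0.98$. At such a point the four signs occurring in the $g$-th coefficient are independent. So the expected squared modulus of this coefficient is $2|\lambda|^2(|\hat a(g)|^2+|\hat a(-g)|^2)$. Therefore
$$
\E\|[\bar\lambda ax+\lambda xa^*,y]\|_2^2\ge0.98\cdot4(1-d^2)d^2\ge(1.9\,d)^2.
$$
For the second commutator put $p=a^*a$. Then $\tau(p)=d^2$, and $\|p\|_2^2\le4d^2$ since $\|a\|\le2$. Hence
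$$
\E\|axa^*\|_2^2=\E\,\tau(pxpx)=\sum_g|\hat p(g)|^2r_\P(g)\le d^4+0.04\,d^2\le(0.35\,d)^2,
$$
and so $\E\|[axa^*,y]\|_2^2\le(0.7\,d)^2$. By the triangle inequality, $\E\|[wxw^*,y]\|_2^2\ge d^2$.
\end{proof}

Let $\theta$ be the dual action of the {\it second} decomposition, so that $\theta_\chi(cv_h)=\chi(h)cv_h$ for $\chi\in\hat H$. It preserves $A$, and $\|\theta_\chi(x)-x\|_2\to0$ as $\chi\to1$ for each $x\in M$.

\begin{lemma}\label{equicont}
If $T$ is not partially rigid and $G_0\subset G$ is a finitely generated subgroup, then
$$
\lim_{\chi\to1}\ \sup_{g\in G_0}d\big(\theta_\chi(u_g)u_g^*\big)=0.
$$
\end{lemma}

\begin{proof}
Fix a separating partition $\P$. Let $\eta=\eta(\chi)$ be the maximum of $\|\theta_\chi(x)-x\|_2$ over its finitely many sign functions, so that $\eta\to0$ as $\chi\to1$. The map $g\mapsto w_g=\theta_\chi(u_g)u_g^*$ is a homomorphism into the unitary group of $A$.

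Let $x,y$ be sign functions of $\P$. The element $\theta_\chi(\alpha_g(x))=w_gu_g\theta_\chi(x)u_g^*w_g^*$ commutes with $\theta_\chi(y)$, and it lies within $\eta$ of $w_g\alpha_g(x)w_g^*$. Hence
$$
\|[w_g\alpha_g(x)w_g^*,y]\|_2\le4\eta\qquad\text{for all }g\in G.
$$
Applying Lemma~\ref{local} to $T_g\P$ and $\P$, we find that
\begin{equation}\label{boot}
d(w_g)\le1/4\quad\Longrightarrow\quad d(w_g)\le4\eta.
\end{equation}
Let $\chi$ be so close to $1$ that $4\eta\le1/8$ and $d(w_s)\le1/8$ for all $s$ in a finite symmetric generating set of $G_0$. If $d(w_g)\le4\eta$, then $d(w_{g+s})\le1/4$, and so $d(w_{g+s})\le4\eta$ by (\ref{boot}). Induction on word length gives $d(w_g)\le4\eta$ for all $g\in G_0$.
\end{proof}

The next lemma is a strong form of a lower bound on the height of the $u_g$ with respect to $H$, in the sense of Ioana, Popa and Vaes \cite{IPV}.

\begin{lemma}\label{compact}
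Under the assumptions of Lemma~\ref{equicont}, there is a map $k\colon G_0\to H$ such that the set $\{u_gv_{k(g)}^*: g\in G_0\}$ is relatively compact in $L^2(A)$.
\end{lemma}

\begin{proof}
Consider the probability measures $m_g(h)=|\tau(u_gv_h^*)|^2$ on $H$. We have $\tau(\theta_\chi(u_g)u_g^*)=\sum_hm_g(h)\chi(h)$. Let $0<\eps\le1/8$. By Lemma~\ref{equicont} there is an open neighborhood $U$ of $1$ in $\hat H$ such that
$$
\sum_{h,h'}m_g(h)m_g(h')\chi(h-h')\ge1-\eps\qquad(\chi\in U,\ g\in G_0).
$$
The mean of $\chi(h)$ over $\chi\in U$ tends to $0$ as $h\to\infty$, so it has modulus at most $1/2$ outside a finite set $F_\eps$. Averaging the inequality over $U$, we see that $h-h'\in F_\eps$ with $m_g\times m_g$-probability at least $1-2\eps$. So some translate of $F_\eps$ has $m_g$-measure at least $1-2\eps$.

Let $k(g)+F_{1/8}$ be such a translate for $\eps=1/8$. It meets the translate obtained for any other $\eps$. Hence
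$$
m_g\big(k(g)+F_{1/8}-F_\eps+F_\eps\big)\ge1-2\eps.
$$
Thus the unit vectors $u_gv_{k(g)}^*$ have uniformly small tails in the basis $\{v_h\}$.
\end{proof}

\begin{lemma}\label{recognize}
Suppose there are $g_n\in G$ and $h_n\in H$ such that $\alpha_{g_n}(b)\to\tau(b)$ weakly for all $b\in B$, and $a_n=u_{g_n}v_{h_n}^*$ converges in $L^2(A)$. Then every $v_h$ is a scalar multiple of some $u_g$.
\end{lemma}

\begin{proof}
The limit $a$ of $a_n$ is a unitary in $A$. Checking on the elements $bu_g$, we see that $u_{g_n}xu_{g_n}^*\to E_A(x)$ weakly for all $x\in M$. Hence
$$
v_{h_n}xv_{h_n}^*=u_{g_n}a_n^*xa_nu_{g_n}^*\to E_A(a^*xa)=E_A(x).
$$
In particular, $\beta_{h_n}(c)\to\tau(c)$ weakly for $c\in C$.

For $x,x'\in M$ define operators on $L^2(M)$ by
$$
\Psi_n(x,x')y=(v_{h_n}xv_{h_n}^*)\,y\,(v_{h_n}x'v_{h_n}^*).
$$
We claim that they converge weakly to an operator $\Psi(x,x')$ which commutes with $\Ad v_k$ for all $k\in H$. For $c,c'\in C$ and $y\in Cv_h$ we have
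$$
\Psi_n(c,c')y=\beta_{h_n}\big(c\beta_h(c')\big)y\to\tau\big(c\beta_h(c')\big)y.
$$
So $\Psi(c,c')$ exists and is a scalar on each subspace $L^2(C)v_h$. These subspaces are invariant under $\Ad v_k$, which proves the claim for $(c,c')$. Left and right multiplications by elements of $A$ commute with $\Ad v_k$, so the claim holds for $(v_hc,c'v_{h'})$. The general case follows from Kaplansky's density theorem and the estimates
$$
\|\Psi_n(x,x')\|\le\|x\|\,\|x'\|,\qquad
|\langle\Psi_n(x,x')y,y'\rangle|\le\|x\|_2\|x'\|_2\|y\|\,\|y'\|.
$$

Now let $b\in B$ be a unitary. Since $\alpha_{g_n}(b)=v_{h_n}a_nba_n^*v_{h_n}^*$, the operator $\Psi(aba^*,ab^*a^*)$ is the weak limit of $y\mapsto\alpha_{g_n}(b)\,y\,\alpha_{g_n}(b^*)$. The same computation, made in the first decomposition, shows that it acts on $L^2(B)u_g$ as the scalar $\tau(b\alpha_g(b^*))$. By freeness, the common fixed space of these operators, as $b$ varies, is $L^2(B)$. This space is therefore invariant under every $\Ad v_k$. So $v_k$ normalizes $B$, and hence is a scalar multiple of some $u_g$.
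\end{proof}

\begin{proof}[Proof of Theorem \ref{rigidity}]
Let $G_0$ be a finitely generated subgroup acting weakly mixingly, and choose $g_n\in G_0$ such that $\alpha_{g_n}(b)\to\tau(b)$ weakly for all $b\in B$. By Lemma~\ref{compact}, a subsequence satisfies the hypotheses of Lemma~\ref{recognize}, with $h_n=k(g_n)$. So Proposition~\ref{join} applies. Since $T$ is not rigid, $C=w^*Bw$ for a unitary $w\in A$. In other words, $\Ad w^*\circ\gamma$ maps $C_T$ onto $C_{T'}$ and $S_T$ onto $S_{T'}$. It therefore has the required form, by the second fact recalled in Section~\ref{s2}.
\end{proof}

For $T'=T$ the theorem computes the group $\Aut(R_T,S_T)$ of automorphisms preserving $S_T$, and confirms the strong conjecture for these actions. Some restriction on rigidity is necessary here, even for $G=\Z$.

\begin{proposition}
If $T$ is weakly mixing and rigid, there is $\gamma\in\Aut(R_T,S_T)$ such that $\gamma(C_T)$ is not inner conjugate to $C_T$.
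\end{proposition}

\begin{proof}
Let $\Gamma$ be the group of automorphisms preserving both $A=S_T$ and $B=C_T$, and let ${\cal U}(A)$ be the unitary group of $A$. If the proposition fails, then by \cite[Theorem 4.2]{NS} the continuous homomorphism
$$
{\cal U}(A)\rtimes\Gamma\to\Aut(R_T,S_T),\qquad(w,\gamma_0)\mapsto\Ad w\circ\gamma_0,
$$
is surjective. Both groups are Polish, so it is open.

Choose $g_n\ne0$ with $\alpha_{g_n}\to\id$, and put $y_n=(u_{g_n}+u_{g_n}^*)/2$ and $w_n=e^{iy_n}$. These sequences are central, so $\Ad w_n\to\id$. By openness there are unitaries $w_n'\to1$ in $A$ such that $w_n'^*w_n$ normalizes $B$, and hence is a scalar multiple of a group element. So $|\tau(w_n)|$ can accumulate only at $0$ and $1$.

However, $\|y_n\|\le1$, $\tau(y_n)=0$ and $\tau(y_n^2)\ge1/2$. Thus ${\rm Re}\,\tau(w_n)\ge\cos1$, and $|\tau(w_n)|$ is bounded away from $1$. This is a contradiction.
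\end{proof}

\section{A spectral criterion}\label{s5}

Although the strong conjecture fails for rigid actions, the main conjecture holds for many of them.

\begin{theorem}\label{spectral}
Let $T$ be weakly mixing, and suppose that the diagonal action of $G$ on $X\times X$ has spectral multiplicity at most two. If $S_{T'}$ is conjugate to $S_T$, then $T'$ is conjugate to $T$.
\end{theorem}

Ageev \cite{Ag} and Ryzhikov \cite{Ry} proved that the Cartesian square of a generic transformation has multiplicity two on the orthogonal complement of the constants. So the theorem applies to a residual subset of $\Aut(X,\mu)$.

\medskip

\begin{proof}
Write $A=L^\infty(Y)$. The probability space $Y$ is identified both with $\hat G$ and with $\hat H$, and we reserve multiplicative notation for $\hat G$. Let $\lambda$ be the Haar measure, and let $\sigma$ be the maximal spectral type of $T$ on $L^2(X)\ominus\C$.

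The left and right actions of $A$ on $L^2(M)\ominus L^2(A)$ define a measure class on $Y^2$. By \cite[Proposition 3.1]{NS}, it is the image of $\lambda\times\sigma$ under $(\ell,k)\mapsto(\ell,\ell k)$. Composing this class with itself, we obtain a class on $Y^3$ which depends only on $A\subset M$. It is the image of $\lambda\times\sigma\times\sigma$ under
$$
(\ell,k_1,k_2)\mapsto(\ell_0,\ell_1,\ell_2)=(\ell,\ell k_1,\ell k_1k_2).
$$
Exchanging $k_1$ and $k_2$ gives a non-singular involution
$$
F(\ell_0,\ell_1,\ell_2)=(\ell_0,\ell_0\ell_1^{-1}\ell_2,\ell_2).
$$
Its fixed points form a null set, since $\sigma$ has no atoms. The action $T'$ is weakly mixing as well, so the group law of $\hat H$ gives a second such involution $F'$.

The representation of $G$ on $L^2(\sigma\times\sigma)$ by the characters $k_1k_2$ is contained in the Koopman representation on $L^2(X\times X)$. By assumption, the map $(k_1,k_2)\mapsto k_1k_2$ is therefore at most two-to-one on a conull set. So the same is true of $(\ell_0,\ell_1,\ell_2)\mapsto(\ell_0,\ell_2)$. Both $F$ and $F'$ preserve the fibres of this map and move almost every point. Hence $F=F'$ almost everywhere.

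Each $v=v_h$ is a character of $\hat H$, so the equality $F=F'$ yields
$$
v(\ell k_1k_2)\overline{v(\ell k_2)}=v(\ell k_1)\overline{v(\ell)}\qquad\text{for almost all }(\ell,k_1,k_2).
$$
Since $T$ is free, no proper closed subgroup of $\hat G$ has full $\sigma$-measure. It follows first that $\ell\mapsto v(\ell k_1)\overline{v(\ell)}$ is constant for $\sigma$-almost all $k_1$, and then that it is constant for all $k_1$. So $v$ is a scalar multiple of a character of $\hat G$, and Proposition~\ref{join} applies.
\end{proof}

\section{Invariance of entropy}\label{s6}

Neshveyev and St{\o}rmer suggested that their entropy conjecture might hold without spectral assumptions. For $G=H=\Z$ they proved that the entropies agree whenever $u_1v_1^*$ has an eigenvalue \cite[Theorem 5.1]{NS}. Lemma~\ref{equicont}, which does not use weak mixing, produces such an eigenvalue.

\begin{theorem}
Let $T$ and $T'$ be ergodic transformations of non-atomic Lebesgue spaces. If $S_T$ and $S_{T'}$ are conjugate, then $h(T)=h(T')$.
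\end{theorem}

\begin{proof}
If both entropies vanish there is nothing to prove, so by symmetry we may assume that $h(T)>0$. Then $T$ has a Bernoulli factor and is not partially rigid.

Identify $A$ with $L^\infty(\R/\Z)$ so that $v_1(\ell)=e^{2\pi i\ell}$. Then $u_1$ is an isomorphism of measure spaces $f\colon\R/\Z\to\T$, and $\theta$ acts on $A$ by translations. Put $f_t(\ell)=f(\ell+t)\overline{f(\ell)}$. By Lemma~\ref{equicont} there is $t_0>0$ such that $|\tau(f_t^n)|^2\ge0.9$ for all $n\in\Z$ and $|t|<t_0$. By Wiener's lemma, the squares of the masses of the atoms of the distribution of $f_t$ add up to at least $0.9$. So $f_t$ takes a constant value $c(t)$ on a set of measure at least $0.9$.

The function $c$ is continuous, since $t\mapsto f_t$ is continuous in measure. The identity $f_{s+t}(\ell)=f_s(\ell+t)f_t(\ell)$ shows that $c(s+t)=c(s)c(t)$ for small $s$ and $t$. Hence $c(t)=e^{2\pi i\kappa t}$ near $0$, for some $\kappa\in\R$. By Fubini's theorem there is $\ell_0$ such that
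$$
f(\ell_0+t)=f(\ell_0)e^{2\pi i\kappa t}
$$
for all $t$ in a set of positive measure. On small subsets of this set $f$ multiplies measure by $|\kappa|$. As $f$ is an isomorphism of measure spaces, $\kappa=\pm1$.

Thus $u_1v_1^{-\kappa}$ has an eigenvalue. Applying \cite[Theorem 5.1]{NS} to $T$ and $(T')^\kappa$, we conclude that $h(T)=h(T')$.
\end{proof}

\end{document}
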